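\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Dehn fillings of CAT(-1) groups]{Dehn fillings of $\CAT(-1)$ groups and actions on spaces with unbounded singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a group acts geometrically on a $\CAT(-1)$ space, then so does every sufficiently long Dehn filling of it along a finite index normal subgroup of an almost malnormal quasiconvex subgroup. In particular, cocompact lattices in $\mathrm{Sp}(m,1)$ have infinite quotients with infinite kernel which are $\CAT(-1)$ groups. By iterating the construction, we obtain a finitely generated group which acts properly on a complete $\CAT(0)$ space, although it has the fixed-point property for, and admits no uniform embedding into, any complete $\CAT(0)$ space whose Izeki-Nayatani invariant is less than $1$.
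\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{G} used expanders as relators to construct infinite groups which cannot act without fixed points on, or embed uniformly into, a wide range of nonpositively curved spaces. This range can be described by the invariant $\delta(Y)\in[0,1]$ of a $\CAT(0)$ space $Y$, due to Izeki and Nayatani \cite{IN}. The fixed-point theorem holds when $\delta(Y)$ is bounded away from $1$ (\cite{IKN}, see also \cite{NS}), and expanders do not embed uniformly into $Y$ when $\delta(Y)<1$ (\cite{K}). Toyoda \cite{T} showed that Gromov's examples of spaces with ``bounded'' singularities satisfy these conditions.

It is natural to ask whether the restriction on singularities is really needed. Expanders of large girth do embed into $\CAT(0)$ spaces, namely into cones over themselves (\cite{G2}, \cite{K}; see the introduction of \cite{BCGO} for recent developments). To embed a \emph{group} containing such graphs, however, one has to attach a cone to every translate of every graph. These translates overlap, and the resulting space is no longer nonpositively curved.

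This is a general difficulty in small cancellation theory. Long Dehn fillings of hyperbolic groups are hyperbolic (\cite{D}, \cite{GM}, \cite{O}), but even if one starts from a $\CAT(-1)$ space, the cone-off construction of Delzant and Gromov \cite{DG} gives a curvature bound only up to an additive error. Such an error cannot always be removed, since there is a hyperbolic group with no geometric action on a $\CAT(0)$ space \cite{OA}. Exact curvature bounds have been obtained when the original space has a special structure. This is so for real hyperbolic manifolds, by the Gromov-Thurston $2\pi$ theorem and its generalization by Fujiwara and Manning \cite{FM}, for cube complexes \cite{W}, and for classical small cancellation quotients of free groups under a uniform $C'(1/6)$ condition (\cite{G2}, \cite{Br}).

Our main theorem shows that no special structure is needed.

\begin{theorem}\label{main}
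Let $G$ be a group acting geometrically on a $\CAT(-1)$ space $X$, and let $H$ be an almost malnormal quasiconvex subgroup of $G$. Then there is a finite set $\Phi\subset H\setminus\{1\}$ such that, for every normal subgroup $N$ of finite index in $H$ with $N\cap\Phi=\emptyset$, the group $G/\ncl{N}$ acts geometrically on a $\CAT(-1)$ space. This space is finite dimensional if $X$ is.
\end{theorem}

Here an action is \textit{geometric} if it is a proper and cocompact isometric action on a proper metric space. The subgroup $H$ is \textit{almost malnormal} if $H\cap gHg^{-1}$ is finite for all $g\notin H$, and $\ncl{N}$ is the normal closure of $N$ in $G$. An element $g$ of infinite order lies in a maximal virtually cyclic subgroup. This subgroup is almost malnormal and quasiconvex, and some power of $g$ generates a normal subgroup of it. Hence we have the following.

\begin{corollary}\label{powers}
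Let $G$ act geometrically on a $\CAT(-1)$ space, and let $g\in G$ have infinite order. Then there is $n_0\ge1$ such that $G/\ncl{g^n}$ acts geometrically on a $\CAT(-1)$ space for every positive multiple $n$ of $n_0$.
\end{corollary}

If $G$ is non-elementary, then so are these quotients for suitable $n$ (\cite{D}). When $G$ is a cocompact lattice in $\mathrm{Sp}(m,1)$ with $m\geq2$, superrigidity implies that all their linear representations have finite image \cite{Ka}. Corollary \ref{powers} shows that superrigidity has no analogue for general finite dimensional $\CAT(-1)$ targets, even a coarse one: the lattice has a non-elementary cocompact action with infinite kernel.

Applying Theorem \ref{main} infinitely many times, we see that the restriction on singularities is essential in both of the results recalled at the beginning.

\begin{theorem}\label{monster}
There is a finitely generated infinite group $\Gamma$ with the following properties.
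\begin{enumerate}[\upshape(i)]
\item $\Gamma$ admits no uniform embedding into any complete $\CAT(0)$ space $Y$ with $\delta(Y)<1$. In particular it admits none into a Hilbert space.
\item Every isometric action of $\Gamma$ on a complete $\CAT(0)$ space $Y$ with $\delta(Y)<1$ has a fixed point.
\item $\Gamma$ acts metrically properly by isometries on a complete $\CAT(0)$ space, and hence embeds uniformly into it.
\end{enumerate}
Moreover, for each $\delta_0<1$ there is an infinite group which acts geometrically on a $\CAT(-1)$ space and has the fixed-point property for all complete $\CAT(0)$ spaces $Y$ with $\delta(Y)\leq\delta_0$.
\end{theorem}

By \cite{T}, (i) and (ii) apply to all the spaces with bounded singularities considered there. Osajda \cite{Os} constructed non-exact groups acting properly on $\CAT(0)$ cube complexes, but those groups embed uniformly into a Hilbert space. We know of no earlier group satisfying both (i) and (iii).

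The main step in the proof of Theorem \ref{main} is to remove the overlaps (Proposition \ref{separate}). We add to $X$ one coordinate for each translate of a convex core of $H$, and make a small conformal change which pushes a geodesic in the direction of that coordinate as long as it stays near that translate. The height which the geodesic reaches records how long it stays there, and this pulls the convex cores apart. A second conformal change then allows us to attach cones.

The set $\Phi$ in Theorem \ref{main} may be much larger than the usual small cancellation conditions require. Accordingly, the relators of $\Gamma$ are deep finite covers of labelled graphs, and our results do not apply to Gromov's random groups themselves. We also do not decide whether some infinite finitely generated group has the fixed-point property for all $\CAT(0)$ spaces, or embeds uniformly into none of them (compare \cite{EMN}).

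\section{Preliminaries on $\CAT(\kappa)$ spaces}

We refer to \cite{BH} for the basic theory of $\CAT(\kappa)$ spaces and hyperbolic groups. All $\CAT(\kappa)$ spaces below are complete. For continuous functions $\varphi$ and $b$ on a geodesic space, we write $\varphi''\geq b$ if this holds in the sense of distributions along every unit speed geodesic. In a $\CAT(-1)$ space, let $d_p$ and $d_C$ be the distances from a point $p$ and from a closed convex set $C$. These functions are convex, and
\begin{equation}\label{convex}
(d_p^2)''\geq2,\qquad (\cosh d_p)''\geq\cosh d_p,\qquad (\sinh d_C)''\geq\sinh d_C
\end{equation}
(see \cite{AB1}).

Let $B$ and $E$ be geodesic spaces, and let $a:B\to[0,\infty)$ be continuous. The \textit{warped product} $B\times_aE$ is the length space in which a curve $(y(t),x(t))$ has speed $(|y'|^2+a(y)^2|x'|^2)^{1/2}$, each fiber over a zero of $a$ being collapsed to a point. We need two cases of a theorem of Alexander and Bishop.

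\begin{theorem}[\cite{AB2}]\label{warped}
Let $0<\kappa\leq1$, let $B$ be a compact $\CAT(-1)$ space, and let $a:B\to[0,\infty)$ be a Lipschitz function with $a''\geq\kappa^2a$. Then $B\times_aE$ is $\CAT(-\kappa^2)$ in each of the following cases.
\begin{enumerate}[\upshape(i)]
\item $\min a=1$ and $E$ is $\CAT(-\kappa^2)$.
\item $B=[0,r_1]$, the only zero of $a$ is $r_1$, and $E$ is $\CAT(a'(r_1)^2)$.
\end{enumerate}
In case {\upshape(i)}, $B\times_a\sigma$ is a convex subset for every geodesic segment $\sigma\subset E$.
\end{theorem}

If $u$ is a bounded Lipschitz function on a length space $Y$, we denote by $e^uY$ the length space obtained by multiplying the element of arc length by $e^u$. The following is a special case of the theorem of Lytchak and Stadler on conformal changes by $\lambda$-convex functions.

\begin{theorem}[\cite{LS}]\label{conformal}
There is $\ve_0>0$ with the following property. If $Y$ is $\CAT(-1)$ and $u$ is a Lipschitz function on $Y$ with $|u|\leq\ve_0$ and $u''\geq-\ve_0$, then $e^uY$ is $\CAT(-1/4)$.
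\end{theorem}

The next lemma lets us use convex functions on $Y$ to study geodesics of $e^uY$.

\begin{lemma}\label{bending}
Let $Y$ be a $\CAT(0)$ space, let $u$ be a bounded $\lambda$-Lipschitz function on $Y$, and let $\gamma$ be a geodesic of $e^uY$, parametrized by the arc length of $Y$. Suppose that $\varphi$ is $\ell$-Lipschitz and satisfies $\varphi''\geq b$ on a neighborhood of $\gamma$ in $Y$. Then
$$
(\varphi\circ\gamma)''\geq b\circ\gamma-4\lambda\ell .
$$
\end{lemma}

\begin{proof}
Let $p:[0,1]\to Y$ be the affine reparametrization of $\gamma|_{[t-h,t+h]}$. Let $\sigma:[0,1]\to Y$ be the geodesic of $Y$ with the same endpoints, and write its length as $2h-s$. The $\CAT(0)$ inequality gives
$$
d(p(\tau),\sigma(\tau))^2\leq\tau(1-\tau)\left(4h^2-(2h-s)^2\right)\leq hs .
$$
Since $p$ is not longer than $\sigma$ in $e^uY$, we have $2h\leq(2h-s)e^{\lambda\sqrt{hs}}$. Thus $s/2h\leq\lambda\sqrt{hs}$, that is, $\sqrt{hs}\leq2\lambda h^2$. Comparing $\gamma(t)$ with $\sigma(1/2)$, we obtain
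$$
\liminf_{h\to0}\frac{\varphi(\gamma(t-h))+\varphi(\gamma(t+h))-2\varphi(\gamma(t))}{h^2}\geq b(\gamma(t))-4\lambda\ell
$$
for every $t$, and the assertion follows.
\end{proof}

We also need convex cores. For manifolds of pinched negative curvature, their existence goes back to Anderson \cite{A}. We include a proof which uses no lower curvature bound.

\begin{lemma}\label{core}
Let $G$ act geometrically on a $\CAT(-1)$ space $X$, and let $H$ be a quasiconvex subgroup. Then $H$ acts cocompactly on a nonempty closed convex subset of $X$.
\end{lemma}

\begin{proof}
Let $O$ be an orbit of $H$. Choose $s>0$ larger than the exponential growth rate of $O$, and put
$$
\varphi(z)=-\frac1s\log\sum_{p\in O}e^{-sd(z,p)} .
$$
Let $r=d(z,O)$, and let $p_0\in O$ be a nearest point to $z$. By quasiconvexity there is a constant $c$ such that the Gromov products satisfy $(p|q)_z\geq r-c$ for all $p,q\in O$. This has two consequences. First, $d(z,p)\geq r+d(p_0,p)-2c$, so that $r-c'\leq\varphi(z)\leq r$ for a constant $c'$. Secondly, the angles $\angle_z(p,q)$ tend to $0$ as $r\to\infty$, uniformly in $p,q\in O$.

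Give $p\in O$ a probability proportional to $e^{-sd_p}$. Along a geodesic we have $d_p''\geq1-(d_p')^2$ by \eqref{convex}, and hence
$$
\varphi''+(\varphi')^2=\mathbb{E}[d_p'']-s\,\mathrm{Var}[d_p']+\mathbb{E}[d_p']^2\geq1-(s+1)\mathrm{Var}[d_p'] .
$$
By the first variation formula, $|d_p'-d_q'|\leq\angle_z(p,q)$ almost everywhere. So there is $r_0>0$ such that $e^{\varphi}$ is convex along all geodesics contained in $\{\varphi>r_0\}$. (To avoid differentiating the series, one applies this computation to its partial sums.) Therefore $\{\varphi\leq r_0\}$ is convex. This set is closed and $H$-invariant, and it lies between $O$ and the $(r_0+c')$-neighborhood of $O$.
\end{proof}

Finally, we recall the algebraic Dehn filling theorem. It applies in our situation because a hyperbolic group is hyperbolic relative to any almost malnormal quasiconvex subgroup \cite{Bo}.

\begin{theorem}[\cite{O}; see also \cite{GM}]\label{osin}
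Let $H$ be an almost malnormal quasiconvex subgroup of a hyperbolic group $G$, and let $\Sigma\subset G$ be finite. Then there is a finite set $\Phi\subset H\setminus\{1\}$ such that, for every normal subgroup $N$ of $H$ disjoint from $\Phi$, we have $\ncl{N}\cap H=N$ and the map $G\to G/\ncl{N}$ is injective on $\Sigma$.
\end{theorem}

Since $G$ has finitely many conjugacy classes of torsion elements, we can arrange in this theorem that $\ncl{N}$ is torsion-free.

\section{Conformal changes which separate convex subsets}

In this section and the next, $G$, $H$ and $X$ are as in Theorem \ref{main}. We put $I=G/H$, and denote the stabilizer of $i\in I$ by $H_i$.

\begin{proposition}\label{separate}
For every $\tau>1$ there is a $\CAT(-1/4)$ space $X'$ with a geometric action of $G$, finite dimensional if $X$ is, with the following properties.
\begin{enumerate}[\upshape(i)]
\item There are an equivariant $1$-Lipschitz inclusion $X\subset X'$ and an equivariant $\tau$-Lipschitz retraction $X'\to X$.
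\item There are nonempty closed convex sets $Q_i\subset X'$, $i\in I$, such that $gQ_i=Q_{gi}$, the group $H_i$ acts cocompactly on $Q_i$, and
$$
\inf_{i\neq j}d(Q_i,Q_j)>0 .
$$
\end{enumerate}
\end{proposition}

We first describe the space. By Lemma \ref{core}, there are closed convex sets $C_i\subset X$ such that $gC_i=C_{gi}$ and $H_i$ acts cocompactly on $C_i$. For each $r>0$, the number of $C_i$ meeting a ball of radius $r$ is uniformly bounded. Since $H$ is quasiconvex and almost malnormal, the $r$-neighborhoods of $C_i$ and $C_j$ intersect in a set of uniformly bounded diameter when $i\neq j$ (see \cite{Bo}).

For a finite set $J\subset I$, let $Z_J$ be the set of vectors $y=(y_i)_{i\in J}$ with $y_i\geq0$ and $|y|\leq1$. We put $y_0=\sqrt{1+|y|^2}$, and regard $Z_J$ as a compact convex subset of the hyperboloid model of hyperbolic space. By Theorem \ref{warped},
$$
Y_J=Z_J\times_{y_0}X
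$$
is $\CAT(-1)$. It contains $X=\{y=0\}$ as a convex subset. We put $y_i=0$ on $Y_J$ for $i\notin J$, so that $Y_J\subset Y_{J'}$ when $J\subset J'$. For a segment $\sigma\subset X$, the convex subset $Z_J\times_{y_0}\sigma$ is a region in a hyperboloid on which each $y_i$ is a linear coordinate. It follows that $y_i''=y_i$ on $Y_J$, and that the distance $\rho_i$ from $C_i$ in $Y_J$ is given by
\begin{equation}\label{rho}
\cosh\rho_i(y,x)=y_0\cosh d(x,C_i).
\end{equation}

Fix smooth nonincreasing functions $f$ and $\psi$ on $[0,\infty)$, and a number $L>4$, such that
\begin{align*}
&f=1\text{ on }[0,2], && f=-1\text{ on }[3,\infty),\\
&\psi=2\text{ on }[0,4], && \psi=0\text{ on }[L,\infty),\qquad\psi''\leq1/4 .
\end{align*}
For small $\ve>0$ we define
$$
X'=\Big\{(y,x)\in\bigcup_JY_J\ \Big|\ y_i\leq\ve\psi(\rho_i)\text{ for all }i\in I\Big\},
\qquad
u=-\ve\sum_{i\in I}y_if(\rho_i).
$$
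Since $\rho_i\geq d(x,C_i)$, there is a number $D$, independent of $\ve$, such that the part of $X'$ over any unit ball of $X$ lies in some $Y_J$ with $|J|\leq D$. From now on we consider only such $J$. We give $X'$ the length metric in which curves are measured locally in the spaces $e^uY_J$.

In what follows, $c_1$ denotes various constants independent of $\ve$. On $Y_J$, the function $u$ is $c_1\ve$-Lipschitz and $|u|\leq c_1\ve$. We also have $u''\geq-c_1\ve$, because $y_i\geq0$, $\rho_i$ is convex and $f$ is nonincreasing. By Theorem \ref{conformal}, $e^uY_J$ is $\CAT(-1/4)$ for small $\ve$.

Before proving Proposition \ref{separate}, we derive an equation for the new coordinates along a geodesic.

\begin{lemma}\label{ode}
Let $\gamma$ be a geodesic of $e^uY_J$ contained in $\{|y|<1\}$ and parametrized by the arc length of $Y_J$. For $i\in I$, put $w=y_i/\ve$. Then there is a continuous function $q$ with $|q-1|\leq c_1\ve$ such that
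\begin{equation}\label{euler}
(e^uw')'\leq e^u\big(qw-f(\rho_i)\big)
\end{equation}
along $\gamma$, with equality on the open set where $w>0$.
\end{lemma}

We use this lemma only when $i\in J$, or when $\rho_i\geq3$ along $\gamma$, and one of these is understood to hold.

\begin{proof}
If $i\notin J$, then $w=0$ and $f(\rho_i)=-1$, and there is nothing to prove. Let $i\in J$, and let $V$ be the gradient of $y_i$ on the hyperboloid. Then
$$
\nabla_\xi V=y_i\xi,\qquad Vy_0=y_iy_0,\qquad Vy_j=\delta_{ij}+y_iy_j .
$$
By \eqref{rho}, for fixed $x$ the function $f(\rho_j)$ is a smooth function of $y_0$ with uniformly bounded derivatives. Hence $y_i+Vu=qy_i-\ve f(\rho_i)$, where $|q-1|\leq c_1\ve$.

Write $\gamma(t)=(y(t),x(t))$, and let $\phi\geq0$ be a test function. We vary $\gamma$ by moving $y(t)$ along the flow of $\phi(t)V$, keeping $x(t)$ fixed. For small positive time the curve remains in $Y_J$. The first variation of the length $\int e^u(|y'|^2+y_0^2|x'|^2)^{1/2}dt$ is
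\begin{multline*}
\int e^u\left(\phi\,Vu+\phi'y_i'+\phi y_i(|y'|^2+y_0^2|x'|^2)\right)dt\\
=\ve\int e^u\left(\phi'w'+\phi(qw-f(\rho_i))\right)dt .
\end{multline*}
It is nonnegative, which is \eqref{euler}. If $w>0$ on the support of $\phi$, then small negative times are also allowed, and the first variation vanishes.
\end{proof}

We will use the lemma through the following comparison principle. Let $\beta\geq0$ be a Lipschitz function along $\gamma$ such that
\begin{equation}\label{barrier}
(e^u\beta')'\leq e^u\big(q\beta-f(\rho_i)\big).
\end{equation}
If $w\leq\beta$ at both ends of $\gamma$, then $w\leq\beta$ on all of $\gamma$. Indeed, on a component of $\{w>\beta\}$ we would have $(e^u(w-\beta)')'\geq0$ with zero boundary values, which is impossible. Note that \eqref{barrier} holds for small $\ve$ whenever
\begin{equation}\label{margin}
\beta''\leq\beta-f(\rho_i)-c+c_1\ve
\end{equation}
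along $\gamma$, provided that $c>0$ and the bounds on $\beta$ and $|\beta'|$ do not depend on $\ve$.

\begin{proof}[Proof of Proposition \ref{separate}]
\textit{Step 1: $X'$ is $\CAT(-1/4)$.}
Let $z\in X'$, and choose $J$ containing all $i$ for which $C_i$ is within distance $L+1$ of the projection of $z$ to $X$. We may assume that $D$ is large enough to allow this. Consider a geodesic of $e^uY_J$ joining two points of $X'$ close to $z$. It lies in $\{|y|<1\}$, since $|y|\leq c_1\ve$ on $X'$. For $i\in J$, the function $\beta=\psi(\rho_i)$ satisfies $\beta''\leq1/4+c_1\ve$ along this geodesic, by Lemma \ref{bending}. Where $\rho_i>3$ we have $\beta-f(\rho_i)\geq1$, and where $\rho_i<4$ the function $\beta$ is the constant $2$. Thus \eqref{margin} holds with $c=3/4$, and the geodesic stays in $X'$.

It follows that small balls of $X'$ are isometric to convex subsets of the spaces $e^uY_J$. So $X'$ is locally compact and locally $\CAT(-1/4)$, and its dimension is at most $\dim X+D$. The group $G$ acts on $X'$ isometrically, by acting on $X$ and permuting the coordinates $y_i$. The projection $X'\to X$ is a proper map. It is $e^{c_1\ve}$-Lipschitz because $y_0\geq1$. Hence $X'$ is proper and the action is geometric. The maps $(y,x)\mapsto(ty,x)$, $0\leq t\leq1$, preserve $X'$ by \eqref{rho}, so $X'$ is contractible. By the Cartan-Hadamard theorem, it is $\CAT(-1/4)$. Since $u=0$ on $X$, property (i) holds for small $\ve$.

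Geodesics of $X'$ are locally geodesics of the spaces $e^uY_J$. So Lemmas \ref{bending} and \ref{ode} and the comparison principle apply along their whole length.

\textit{Step 2: the sets $Q_j$.}
Let $P_j\subset X'$ be the set of points $(y,x)$ with $x\in C_j$, $y_j=\ve$, and $y_i=0$ for $i\neq j$. Let $Q_j$ be its closed convex hull in $X'$. By \eqref{convex} and Lemma \ref{bending}, $\sinh\rho_j$ is convex along geodesics of $X'$ contained in $\{\rho_j>1\}$, if $\ve$ is small. Thus $\{\rho_j\leq1\}$ is convex in $X'$, and
\begin{equation}\label{near}
\rho_j\leq1\quad\text{on }Q_j .
\end{equation}
In particular $H_j$ acts cocompactly on $Q_j$. It remains to bound $d(Q_i,Q_j)$ from below for $i\neq j$.

If $\rho_i\geq3$ on $Q_j$, then $d(Q_i,Q_j)\geq1$ by \eqref{near}. Otherwise let $x_0\in X$ be the projection of a point of $Q_j\cap\{\rho_i<3\}$, and let $\sigma$ be the distance from $x_0$ in the spaces $Y_J$. Since the $3$-neighborhoods of $C_i$ and $C_j$ have uniformly bounded intersection, there is a constant $P$, independent of $i$, $j$ and $\ve$, such that
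$$
f(\rho_i)=-1\quad\text{on }Q_j\cap\{\sigma>P\}.
$$

\textit{Step 3: an upper bound for $y_i$ on $Q_j$.}
Fix a smooth nondecreasing function $\theta$ which equals $e^{r^2}$ for $0\leq r\leq P+1$ and is constant for large $r$. Fix $c>0$ so small that $c\theta\leq1/4$ and $c|\theta''|\leq1/4$, and put $\beta=1-c\theta(\sigma)$. We check \eqref{margin} along a geodesic in $Q_j$.

Where $\sigma<P+1$, we have $(e^{\sigma^2})''\geq2e^{\sigma^2}$ in $Y_J$ by \eqref{convex}. So Lemma \ref{bending} gives
$$
\beta''\leq-2c\theta(\sigma)+c_1\ve\leq\beta-1-c+c_1\ve\leq\beta-f(\rho_i)-c+c_1\ve .
$$
Where $\sigma>P$, we have $\beta''\leq1/4+c_1\ve$ and $\beta-f(\rho_i)\geq1$. Thus \eqref{margin} holds everywhere. For small $\ve$, the closed set $Q_j\cap\{y_i\leq\ve\beta\}$ is therefore convex. Since it contains $P_j$, it is all of $Q_j$, and
\begin{equation}\label{upper}
y_i\leq(1-c)\ve\quad\text{on }Q_j .
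\end{equation}

\textit{Step 4: a lower bound for $y_i$ on $Q_i$.}
Along a geodesic in $Q_i$ we have $f(\rho_i)=1$ by \eqref{near}. If $\ve$ is small, then \eqref{euler} gives $(e^uw')'\leq0$ on the set where $w<1-c/2$. So if $w\geq1-c/2$ at both ends, the same holds along the whole geodesic. Since $w=1$ on $P_i$, we conclude that
\begin{equation}\label{lower}
y_i\geq(1-c/2)\ve\quad\text{on }Q_i .
\end{equation}
The function $y_i$ is $2$-Lipschitz on $X'$. By \eqref{upper} and \eqref{lower}, we have $d(Q_i,Q_j)\geq c\ve/4$.
\end{proof}

\section{Proof of the filling theorem}

We prove Theorem \ref{main} in a form which can be iterated. The theorem itself follows by rescaling the metric.

\begin{proposition}\label{filling}
Let $x\in X$, $\tau>1$ and $R>0$. Then there are $\kappa>0$ and a finite set $\Phi\subset H\setminus\{1\}$ such that the following holds for every normal subgroup $N$ of finite index in $H$ disjoint from $\Phi$. The group $\ncl{N}$ is torsion-free, $\ncl{N}\cap H=N$, and $\bar G=G/\ncl{N}$ acts geometrically on a $\CAT(-\kappa^2)$ space $\bar X$, finite dimensional if $X$ is. Moreover there is $\bar x\in\bar X$ such that
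\begin{enumerate}[\upshape(i)]
\item $d(\bar x,\bar g\bar x)\leq d(x,gx)$ whenever $g\in G$ maps to $\bar g\in\bar G$;
\item every $\bar g\in\bar G$ with $d(\bar x,\bar g\bar x)\leq R$ has a lift $g\in G$ with $d(x,gx)\leq\tau d(\bar x,\bar g\bar x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The statement is invariant under rescaling, since $R$ is arbitrary. By Proposition \ref{separate}, we may therefore assume that $X$ itself contains sets $Q_i$ as in that proposition, and that $d(Q_i,Q_j)>3\eta$ for all $i\neq j$ and some $\eta>0$.

We first attach collars whose width decreases as one leaves $X$. Let $W$ be obtained from $X$ by gluing $[0,1]\times_{\cosh t}Q_i$ along $\{0\}\times Q_i$ for every $i$. It is $\CAT(-1)$ by Theorem \ref{warped} and Reshetnyak's gluing theorem. Put
$$
b_i=d(\,\cdot\,,\{1\}\times Q_i)-1 .
$$
This function equals $-t$ on the $i$-th collar, and equals the distance from $Q_i$ elsewhere.

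We claim that $b_i''\geq-c_2$ for a universal constant $c_2$. Let $\pi:W\to Q_i$ be the nearest point projection, so that $z^+=(1,\pi(z))$ is the point of $\{1\}\times Q_i$ nearest to $z$. Let $z_1,z_2\in W$ be at a small distance $h$. Let $m$ be their midpoint, and let $m^+$ be the midpoint of $z_1^+$ and $z_2^+$. The points $z_1^+$ and $z_2^+$ lie on the upper edge of the convex strip $[0,1]\times_{\cosh t}[\pi(z_1),\pi(z_2)]$. This strip is a region of the hyperbolic plane, and its base has length at most $h$. Hence $m^+$ is within distance $O(h^2)$ of the upper edge. By the convexity of the metric,
$$
b_i(m)+1\leq d(m,m^+)+O(h^2)\leq\frac{b_i(z_1)+b_i(z_2)}{2}+1+O(h^2),
$$
which proves the claim.

Fix a smooth nondecreasing function $U$ on $[-1,\infty)$ with $U'=1$ on $[-1,0]$ and $U=0$ on $[\eta,\infty)$. For a new small parameter $\ve>0$, put
$$
u=\ve\sum_{i\in I}U(b_i).
$$
The supports of the summands are uniformly separated. So $-c_1\ve\leq u\leq0$ and $u''\geq-c_1\ve$, and $e^uW$ is $\CAT(-1/4)$ by Theorem \ref{conformal}.

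In $e^uW$, the $i$-th collar is a warped product over an interval with coordinate $r$, where
$$
dr=e^{\ve U(-t)}dt,\qquad a=e^{\ve U(-t)}\cosh t ,
$$
and $r=0$ at $t=0$. We compute
$$
\frac{da}{dr}=\sinh t-\ve\cosh t,\qquad
\frac{d^2a}{dr^2}=e^{-\ve U(-t)}(\cosh t-\ve\sinh t)\geq\frac a2 .
$$
Let $r_0$ be the value of $r$ at which $\tanh t=\ve/2$. Then $a'(r_0)<0$. Put $\kappa=-a'(r_0)/2a(r_0)$, which is less than $1/2$ for small $\ve$. We redefine $a$ for $r\geq r_0$ by
$$
a(r)=a(r_0)\big(\cosh\kappa(r-r_0)-2\sinh\kappa(r-r_0)\big).
$$
The new function is $C^1$ and satisfies $a''\geq\kappa^2a$ up to its first zero $r_1$, and $a'(r_1)<0$. By convexity,
\begin{equation}\label{slope}
a(r)\geq a(0)-\ve r\geq1-c_1\ve-\ve r .
\end{equation}
Let $\widehat X$ be obtained from $e^uW$ by replacing each collar with the cone $[0,r_1]\times_aQ_i$.

Choose $\Phi$ by Theorem \ref{osin} so that $K=\ncl{N}$ is torsion-free and $K\cap H=N$. Put $N_i=K\cap H_i$. Since $N_i$ is normal in $H_i$, and $H_i$ acts properly and cocompactly on $Q_i$, we can enlarge $\Phi$ so that each nontrivial element of $N_i$ moves every point of $Q_i$ by at least $2\pi/|a'(r_1)|$. Then the compact, nonpositively curved space $Q_i/N_i$ has no closed geodesic shorter than this. Hence it is $\CAT(a'(r_1)^2)$ by \cite[II.4.16]{BH}.

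Let $\bar X=\widehat X/K$. (Quotients of this kind are the rotation families of \cite{G2}.) The group $K$ acts freely and properly on the complement of the cone points. So $\bar X$ is obtained from $X/K$ by attaching copies of
$$
[0,r_1]\times_a(Q_i/N_i)
$$
along disjoint embedded subspaces. On the open set $\{r>0\}$ it is locally $\CAT(-\kappa^2)$ by Theorem \ref{warped}(ii). On the open set $(X/K)\cup\{r<r_0\}$ it is locally isometric to $e^uW$. Since $\pi_1(X/K)=K$ is generated by the groups $N_i$, van Kampen's theorem shows that $\bar X$ is simply connected. The cones are compact and form a locally finite family, and their stabilizers $H_i/N_i$ are finite. So $\bar X$ is proper and $\bar G$ acts on it geometrically. It is $\CAT(-\kappa^2)$ by the Cartan-Hadamard theorem, and $\dim\bar X\leq\dim X+1$.

Let $\bar x$ be the image of $x$. Then (i) holds because $u\leq0$. By \eqref{slope}, we can choose $\ve$ so small that $r_1>R$, that $a\geq1/\tau$ on $[0,R]$, and that $e^u\geq1/\tau$. A geodesic of length at most $R$ from $\bar x$ to $\bar g\bar x$ then avoids the cone points. It lifts to a path in $\widehat X$ from $x$ to $gx$, for some lift $g$ of $\bar g$, on which $r\leq R$. Projecting the cones to their bases increases the length of this path by a factor at most $\tau$. This proves (ii).
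\end{proof}

\section{Infinite sequences of fillings}

Let $F$ be a free group with a finite basis $S$. For a nontrivial finitely generated subgroup $H_k$ of $F$, let $T_k$ be the minimal $H_k$-invariant subtree of the Cayley tree.

\begin{definition}
A sequence $H_1,H_2,\ldots$ of such subgroups has \textit{bounded pieces} if for each $k$ there is $p_k\geq1$ such that
$$
\mathrm{diam}(T_k\cap gT_l)\leq p_k
$$
for all $l$ and all $g\in F$, except when $l=k$ and $g\in H_k$.
\end{definition}

\begin{proposition}\label{limit}
Suppose that $H_1,H_2,\ldots$ has bounded pieces. For each $k$, fix a decreasing sequence of finite index normal subgroups of $H_k$ with trivial intersection. Choose $N_k$ sufficiently far along the $k$-th sequence, depending on $N_1,\ldots,N_{k-1}$, and put
$$
G_k=F/\ncl{N_1,\ldots,N_k},\qquad\Gamma=F/\ncl{N_1,N_2,\ldots}.
$$
Then each $G_k$ acts geometrically on a $\CAT(-1)$ space, each $H_k/N_k$ injects into $\Gamma$, and $\Gamma$ acts metrically properly on a complete $\CAT(0)$ space.
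\end{proposition}

We always choose $N_k$ so that the labelled graph $\Theta_k=T_k/N_k$ has girth greater than $12p_k$. Then the graphs $\Theta_1,\ldots,\Theta_k$ form a graphical presentation of $G_k$ satisfying the condition $Gr'(1/12)$ of \cite{Gru}. Indeed, two paths in $\Theta_j$ with the same image in $T_j/H_j$ differ by a label preserving automorphism. We use Greendlinger's lemma, which holds for such presentations by the graphical van Kampen lemma of \cite{Gru}: \textit{a nonempty cyclically reduced word which is trivial in $G_k$ has a cyclic subword which labels more than $3/4$ of a simple closed path in one of $\Theta_1,\ldots,\Theta_k$.}

\begin{lemma}\label{persist}
The group $H_{k+1}$ injects into $G_k$, and its image is undistorted and malnormal.
\end{lemma}

\begin{proof}
Write $H=H_{k+1}$ and $T=T_{k+1}$, and call a word a $T$-\textit{word} if it labels a segment of $T$. On a simple closed path in $\Theta_j$ with $j\leq k$, a subpath labelled by a $T$-word occupies less than $1/12$ of the length. A subpath labelled by a geodesic word of $G_k$ occupies at most $1/2$.

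Suppose that a $T$-word $w$ equals a shorter geodesic word $v$ in $G_k$. The cyclic reduction of $wv^{-1}$ consists of a $T$-word and a shorter, possibly empty, geodesic word. If the subword given by Greendlinger's lemma contains the whole $T$-word, it occupies less than $1/6$ of the closed path. Otherwise it consists of at most one geodesic word and two $T$-words, and occupies less than $2/3$. Both cases are impossible. So $T$ embeds isometrically into the Cayley graph of $G_k$, and $H$ is embedded and undistorted.

Next suppose that $ghg^{-1}=h'$ in $G_k$, where $h,h'\in H\setminus\{1\}$ and $g\in G_k\setminus H$. Choose vertices $o,o'\in F$ on the axes of $h$ and $h'$ in $T$. Put $w=o^{-1}ho$ and $w'=o'^{-1}h'o'$, and let $v$ be a geodesic word for $o'^{-1}go$. Then $vw^nv^{-1}w'^{-n}$ is trivial in $G_k$ for every $n$. The element $\tilde g=o'vo^{-1}$ of $F$ is a lift of $g$, so $\mathrm{diam}(T\cap\tilde gT)\leq p_{k+1}$. Hence cyclic reduction removes at most $|v|+p_{k+1}$ letters from each end of $w^n$ and of $w'^{-n}$. For large $n$ we are left with two very long $T$-words, separated by two possibly empty geodesic words. The subword given by Greendlinger's lemma again consists of at most one geodesic word and two $T$-words, which is impossible.
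\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
Let $X_0$ be the Cayley tree of $G_0=F$, and let $x_0\in X_0$. Fix numbers $\tau_k>1$ with $\prod_k\tau_k\leq2$. Suppose that $G_{k-1}$ acts geometrically on a pointed space $(X_{k-1},x_{k-1})$ which is $\CAT(-1)$ after rescaling. By Lemma \ref{persist}, $H_k$ is a malnormal quasiconvex subgroup of $G_{k-1}$. Apply Proposition \ref{filling} with $\tau=\tau_k$ and $R=k$, all distances being measured in the original scale. For sufficiently deep $N_k$ we obtain $(X_k,x_k)$. The finite group $H_k/N_k$ injects into $G_k$. It also injects into $\Gamma$, because all the later kernels are torsion-free.

Let $(X_\omega,x_\omega)$ be an ultralimit of the pointed spaces $(X_k,x_k)$. It is a complete $\CAT(0)$ space. The group $F$ acts on it by Proposition \ref{filling}(i), and the action factors through $\Gamma$. Given $r>0$, fix $j\geq2r$. If $g\in F$ satisfies $d(x_\omega,gx_\omega)<r$, then $d(x_k,gx_k)<r$ for some $k\geq j$. Applying Proposition \ref{filling}(ii) repeatedly, we lift the image of $g$ in $G_k$ to an element of $G_j$ which moves $x_j$ by at most $2r$. There are only finitely many such elements of $G_j$. So the action of $\Gamma$ is metrically proper.
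\end{proof}

\section{The Izeki-Nayatani invariant and the proof of Theorem \ref{monster}}

\begin{definition}[\cite{IN}]
Let $Y$ be a $\CAT(0)$ space. For a finitely supported probability measure $\mu$ on $Y$ which is not a Dirac measure, with barycenter $\bar\mu$, put
$$
\delta(\mu)=\inf_\phi\frac{\|\int\phi\,d\mu\|^2}{\int\|\phi\|^2d\mu}.
$$
Here $\phi$ runs over the $1$-Lipschitz maps from the support of $\mu$ to a Hilbert space such that $\|\phi(p)\|=d(p,\bar\mu)$. The \textit{Izeki-Nayatani invariant} is $\delta(Y)=\sup_\mu\delta(\mu)$.
\end{definition}

Let $\Omega_m$ be the Cayley graph of $\mathrm{SL}_2(\mathbb{Z}/3^m)$ with respect to
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
These graphs form a tower of regular coverings. They are expanders by Selberg's theorem (see \cite{Lu}), and their girth grows linearly in $m$ by the argument of \cite{M}. In particular, the ratio of diameter to girth is bounded.

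By the spectral gap, there is a constant $\gamma_0$ such that the variance of any Hilbert space valued map on the vertices of $\Omega_m$ is at most $\gamma_0$ times the mean squared length of the images of the edges. Let $\xi$ be a map from the vertices to $Y$, and let $\bar\xi$ be the barycenter of the image of the uniform measure. Applying this inequality to the maps $\phi\circ\xi$, we obtain, as in \cite{IN},
\begin{equation}\label{poincare}
(1-\delta(Y))\,\mathbb{E}_v\,d(\xi(v),\bar\xi)^2\leq\gamma_0\,\mathbb{E}_{v\sim v'}\,d(\xi(v),\xi(v'))^2 .
\end{equation}

We will also use the following criterion of Izeki, Kondo and Nayatani.

\begin{theorem}[\cite{IKN}]\label{nstep}
Let a group act isometrically on a $\CAT(0)$ space $Y$, and let $\nu$ be a finitely supported symmetric probability measure whose support generates the group. Put $E_n(y)=\sum_g\nu^{*n}(g)\,d(y,gy)^2$. If there is $n\geq2$ such that $E_n(y)\leq(n-1)E_1(y)$ for all $y\in Y$, then the action has a fixed point.
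\end{theorem}

A labelling of the oriented edges of $\Omega_m$ by elements of $F$, opposite orientations having inverse labels, defines a homomorphism $\pi_1(\Omega_m)\to F$. We construct two families of labellings, one for each of the properties (i) and (ii) in Theorem \ref{monster}.

The \textit{first family} is given by Osajda's theorem \cite{Os} on graphs of bounded degree whose girth tends to infinity and is comparable to their diameter. It provides a finite alphabet $S_0$ and reduced labellings of infinitely many of the $\Omega_m$ by letters of $S_0^{\pm1}$ with the following property. The label of a non-backtracking path in $\Omega_m$ of length at least $\mathrm{girth}(\Omega_m)/12$ occurs on no other path in any of these graphs. (Covers of such labelled graphs were also used as relators in \cite{AT}.) We let $F$ be the free group on $S=S_0\sqcup\{a,b\}$.

The \textit{second family} follows Gromov's idea of imitating a random walk on the group by paths in a randomly labelled graph. It consists of finitely many labellings for each $n\geq2$, which we call the labellings of \textit{level} $n$. Fix $m=m(n)$ with $\mathrm{girth}(\Omega_m)>2n+3$. For a positive integer $q$, a \textit{symbol} is a triple $(i,s,\pm)$ with $1\leq i\leq q$ and $s\in S\cup\{1\}$. We call $i$ its \textit{index}. Reversing an edge changes the sign of its symbol.

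\begin{lemma}\label{symbols}
For sufficiently large $q$ there is a finite collection of assignments of symbols to the oriented edges of $\Omega_m$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item In each assignment, different unoriented edges have different indices.
\item Non-backtracking paths of length $2n+3$ in two different assignments never have the same sequence of indices.
\item For $l\in\{1,n\}$ and each non-backtracking path of length $l$, the distribution of its symbols over the collection lies between $1/2$ and $2$ times the uniform distribution on sequences of $l$ symbols with distinct indices.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $q^{n+1}$ assignments independently and uniformly among those satisfying (i), and let $q\to\infty$. The probability that (ii) fails is $O(q^{2n+2}q^{-2n-3})$. In (iii), the number of occurrences of a given sequence on a given path is binomial, with mean at least a constant times $q$. There are only polynomially many sequences, so (iii) holds with probability tending to $1$ by the Chernoff bound.
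\end{proof}

Fix such a collection with $q\geq n^4$. Choose an integer $M_n\geq10q$, with $M_n>3M_{n-1}$ if $n>2$, and put
$$
e_i=M_n+3i,\qquad w_i=a^{e_i}b^3a^{e_i}b^3a^{e_i}\qquad(1\leq i\leq q).
$$
The labellings of level $n$ are obtained by replacing each symbol $(i,s,\pm)$ with $(sw_i)^{\pm1}$. Let $\nu_n$ be the image in $F$ of the uniform measure on symbols. It is symmetric, and its support generates $F$ because $s=(sw_i)w_i^{-1}$.

\begin{lemma}\label{pieces}
Each labelling in the two families defines an injective homomorphism $\pi_1(\Omega_m)\to F$, and the sequence of all their images has bounded pieces.
\end{lemma}

\begin{proof}
Within the first family, this is the property quoted above.

Consider the label of a non-backtracking path in a labelling of level $n$. Consecutive edges have different indices $i$ and $j$. Cancellation can therefore take place only in the junctions $a^{\pm e_i}za^{\pm e_j}$, where $z$ is a word of length at most $2$. Since $|e_i-e_j|\geq3$, a junction reduces to a nonempty word which begins and ends with $a^{\pm1}$ and does not contain $b^{\pm3}$. So the subword $(b^3a^{e_i}b^3)^{\pm1}$ of each edge, which we call its \textit{marker}, survives. This proves injectivity. No other subword of the reduced label has the form of a marker of level $n$, because $e_i+e_j-2>e_q$.

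Every segment of the corresponding minimal subtree lies on an axis, and so is labelled by a subword of such a reduced label. Suppose that $T_k$ and $T_l$ both come from level $n$, and that $T_k\cap gT_l$ is so long that it contains $2n+3$ consecutive markers. Then $k=l$ by Lemma \ref{symbols}(ii). By Lemma \ref{symbols}(i), two markers of $T_k$ with the same index come from the same edge of $\Omega_m$, and hence differ by an element of $H_k$. Since $g$ maps one such marker to another and $F$ acts freely, we have $g\in H_k$.

A word common to a tree of the first family and a tree of the second family involves only letters of $S_0^{\pm1}$, so it has length at most $2$. Finally, consider a word common to trees of levels $n<n'$. Each power of $a$ in it has length at most $3M_n<M_{n'}$. So it does not contain the whole central power of any marker of level $n'$. It therefore consists of at most four powers of $a$ and eight other letters, and its length is at most $12M_n+8$. As each level has finitely many labellings, the lemma follows.
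\end{proof}

\begin{proof}[Proof of Theorem \ref{monster}]
Enumerate the subgroups in Lemma \ref{pieces} as $H_k\cong\pi_1(\Omega_{m_k})$. Apply Proposition \ref{limit} with $N_k=\pi_1(\Omega_{m_k'})$, where $m_k'$ is sufficiently large and
$$
|\Omega_{m_k'}|\geq k\,|\Omega_{m_k}| .
$$
The resulting group $\Gamma$ satisfies (iii). It is infinite, since it contains the groups $H_k/N_k$. Lift the $k$-th labelling to $\Omega_{m_k'}$. Multiplying the labels along paths from a base vertex gives a well-defined map $\alpha_k$ from the vertices of $\Omega_{m_k'}$ to $\Gamma$. It is injective on each fiber over $\Omega_{m_k}$, because $H_k/N_k$ injects into $\Gamma$.

To prove (i), suppose that $\iota:\Gamma\to Y$ is a uniform embedding and $\delta(Y)<1$. For the labellings in the first family, the maps $\iota\circ\alpha_k$ are uniformly Lipschitz. By \eqref{poincare}, each of them sends at least half of the vertices into a ball whose radius does not depend on $k$. The number of elements of $\Gamma$ which $\iota$ sends into such a ball is at most a constant $c$. Hence $|\Omega_{m_k'}|\leq2c|\Omega_{m_k}|$, which is false for large $k$.

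To prove (ii), let $\Gamma$ act on $Y$, where $\delta(Y)\leq\delta_0<1$. Put $A=\gamma_0/(1-\delta_0)$, fix $n\geq16A+2$, and define $E_1$ and $E_n$ by using $\nu_n$. For $y\in Y$, let $E_n^*(y)$ be the average of $d(y,g_1\cdots g_ny)^2$ over the sequences of $n$ symbols with distinct indices, where $g_j$ is the label given by the $j$-th symbol.

For each labelling of level $n$, apply \eqref{poincare} to the map $v\mapsto\alpha_k(v)y$. Both endpoints of a uniformly random non-backtracking path of length $n$ are uniformly distributed. So the mean squared distance between their images is at most $4A$ times the mean squared length of the image of an edge. Averaging over the labellings of level $n$, and using Lemma \ref{symbols}(iii), we get
$$
E_n^*(y)\leq16A\,E_1(y).
$$
For $n$ independent uniform symbols, the event that two indices coincide has probability at most $n^2/q$, and it is independent of any single symbol. Since $d(y,g_1\cdots g_ny)^2\leq n\sum_jd(y,g_jy)^2$, this event contributes at most $n^4E_1(y)/q\leq E_1(y)$ to $E_n(y)$. Therefore
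$$
E_n(y)\leq(16A+1)E_1(y)\leq(n-1)E_1(y),
$$
and there is a fixed point by Theorem \ref{nstep}.

This argument used only the finitely many labellings of level $n$, and $n$ depends only on $\delta_0$. So it also applies to $G_k$ for large $k$. The group $G_k$ is infinite and acts geometrically on a $\CAT(-1)$ space, which proves the last assertion.
\end{proof}

\end{document}
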